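\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\Ll}{L^2_{\log}}
\newcommand{\imu}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
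\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Scattering for the 3D stochastic Zakharov system]{Global existence and scattering for the three dimensional stochastic Zakharov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that strong non-conservative noise prevents blowup for all times in the three dimensional Zakharov system. For arbitrary data in the energy space and noise of strength $\gamma$, the solution is global and its wave component scatters, outside an event of probability $O(|\gamma|^{-1/2})$. The rescaled Schr\"odinger component scatters too if the wave datum satisfies a logarithmic condition at frequency zero. Under the same condition we obtain small data scattering for the deterministic system, without symmetry, angular regularity or spatial weights. The main tool is a global trilinear estimate in spaces of bounded quadratic variation. Its proof uses the modulus of one free wave as a smoothing weight for another.
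\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The Zakharov system}
Let $\beta$ be a real Brownian motion on a stochastic basis $(\Omega,\mathscr F,\{\mathscr F_t\},\mathbb P)$, let $\phi\in\mathbb C$, and put $\gamma:=\Im\phi$. This paper concerns the long-time behavior of solutions to
\begin{equation}\label{SZ}
\left\{\begin{aligned}
\imu\dd X+\Delta X\dd t&=\Re(Y)X\dd t-\tfrac{\imu}{2}|\phi|^2X\dd t+\imu X\dd W,\qquad W=\imu\phi\beta,\\
\imu\dd Y+|\na|Y\dd t&=-|\na||X|^2\dd t,\\
(X(0),Y(0))&=(X_0,Y_0)\in H^1(\R^3)\times L^2(\R^3).
\end{aligned}\right.
\end{equation}
The data are deterministic and the stochastic term is an It\^o differential. For $\phi=0$ this is Zakharov's model of Langmuir waves in first order form. If $\gamma\ne0$, the mass of $X$ is not conserved pathwise, and the noise is called non-conservative.

Herr, R\"ockner, Spitz and Zhang \cite[Theorem 1.7]{HRSZ25} proved that, for each fixed $T<\infty$, the probability of blowup in $[0,T]$ tends to zero as $|\gamma|\to\infty$. Their constants depend on $T$, so the theorem leaves global existence and asymptotic behavior undecided. We address both questions here.

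\medskip
\paragraph{\bf The deterministic Zakharov system}
Local well-posedness in the energy space goes back to Bourgain and Colliander \cite{BC96}. Finite time blowup in dimension three was established recently: Yin \cite{Y26} constructed asymptotically self-similar solutions, and Liu \cite{L26} treated radial data of negative energy.

Small energy scattering in dimension three was proved by Guo and Nakanishi \cite{GN14} for radial data. Radial symmetry was replaced by angular regularity in \cite{GLNW14,G16}, and Hani, Pusateri and Shatah \cite{HPS13} treated data in weighted Sobolev spaces. For general non-radial data in the energy space the problem is recorded as open in \cite{GN26}. More is known in dimensions $d\ge4$, where dispersion is stronger. There Candy, Herr and Nakanishi \cite{CHN21,CHN23} obtained global estimates for the Schr\"odinger equation with a free wave potential.

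\medskip
\paragraph{\bf The stochastic case}
Barbu, R\"ockner and Zhang \cite{BRZ17} showed that non-conservative noise prevents blowup with high probability for nonlinear Schr\"odinger equations. For the Zakharov system, global existence and scattering with high probability were proved by Herr, R\"ockner, Spitz and Zhang \cite{HRSZ24} for $d=4$, and by Spitz, Zhang and Zhao \cite{SZZ26} for $d\ge4$ in a range of Sobolev spaces. Both papers build on \cite{CHN21,CHN23} and do not cover $d=3$. In the physical dimension we know of no result beyond the finite time theorem of \cite{HRSZ25}.

\subsection{Main results}

\begin{definition}\label{Def}
A solution of \eqref{SZ} up to a stopping time $\tau$ is an adapted process $(X,Y)$ such that, almost surely, $(X,Y)\in C([0,\tau);H^1\times L^2)$, $X\in L^2_{\rm loc}([0,\tau);W^{1,6})$, and the integrated form of \eqref{SZ} holds in $H^{-1}\times H^{-1}$.
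\end{definition}

The solutions of \eqref{SZ} constructed in \cite{HRSZ25} belong to this class. Set
\[
\cE(t):=\exp\big(\imu\phi\beta(t)-\tfrac12(|\phi|^2-\phi^2)t\big).
\]
Let $\dot P_\mu$, $\mu\in2^\Z$, be the homogeneous Littlewood--Paley projections. We denote by $\Ll$ the space of all $g\in L^2(\R^3)$ with
\begin{equation}\label{Llog}
\|g\|_{\Ll}:=\sum_{\mu<1}(1+|\log\mu|)^3\|\dot P_\mu g\|_{L^2}+\Big(\sum_{\mu\ge1}\|\dot P_\mu g\|_{L^2}^2\Big)^{\frac12}<\infty .
\end{equation}
This norm is translation invariant and differs from the $L^2$-norm only at low frequencies. It is finite if $\int\log^8(2+|\xi|^{-1})|\hat g|^2\dd\xi<\infty$. In particular, $\Ll$ contains $L^2\cap\dot H^{-\ve}$ for every $\ve>0$, and $L^2\cap L^p$ for every $1\le p<2$.

\begin{theorem}[Global existence and scattering by noise]\label{Thm-Noise}
Let $(X_0,Y_0)\in H^1\times L^2$. For every $\phi$, system \eqref{SZ} has a unique maximal solution $(X,Y)$, defined on $[0,\tau^*)$. There is a constant $C=C(\|X_0\|_{H^1},Y_0)$ such that, for $\gamma\neq0$, the following holds with probability at least $1-C|\gamma|^{-1/2}$.
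\begin{enumerate}
\item[(i)] We have $\tau^*=\infty$. As $t\to\infty$, $\|X(t)\|_{H^1}=O(e^{-\gamma^2t/2})$ and $e^{-\imu t|\na|}Y(t)$ converges in $L^2$.
\item[(ii)] If $Y_0\in\Ll$, then $e^{-\imu t\Delta}\cE(t)^{-1}X(t)$ also converges in $H^1$.
\end{enumerate}
\end{theorem}

The two convergence statements together are the notion of scattering used in \cite{HRSZ24,SZZ26}. Our estimates also apply without noise.

\begin{theorem}[Scattering without noise]\label{Thm-Det}
Let $\phi=0$. For every $Y_0\in\Ll$ there is $\ve>0$ such that, if $\|X_0\|_{H^1}\le\ve$, then $\tau^*=\infty$ and $(e^{-\imu t\Delta}X(t),e^{-\imu t|\na|}Y(t))$ converges in $H^1\times\Ll$ as $t\to\infty$. One $\ve$ works for all $Y_0$ in a neighborhood of zero in $\Ll$.
\end{theorem}

\begin{remark}
Theorem \ref{Thm-Noise}(i) covers the whole energy space. Theorem \ref{Thm-Noise}(ii) and Theorem \ref{Thm-Det} miss it by the low frequency condition in \eqref{Llog}, and we do not know whether this condition can be dropped. Thus Theorem \ref{Thm-Det} answers the question in \cite{GN26} only up to a logarithm. It does not contain the results of \cite{GN14,GLNW14,G16}, which need no such condition.
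\end{remark}

\paragraph{\bf Organization of the paper}
Section \ref{Sec-Mot} reduces \eqref{SZ} to a random system and describes the method. Section \ref{Sec-Weight} contains the weighted estimates, and Section \ref{Sec-Multi} the trilinear and bilinear estimates. The maximal solution is constructed in Section \ref{Sec-WP}. The proofs of the two theorems are completed in Sections \ref{Sec-Noise} and \ref{Sec-Det}.

\section{Motivation}\label{Sec-Mot}

\subsection{The rescaling transformation}
Following \cite{BRZ17,HRSZ25}, write $X=\cE z$ and $Y=v$. The scalar process $\cE$ satisfies $\mathrm d\cE=\cE(\mathrm dW-\frac12|\phi|^2\dd t)$. By It\^o's product rule, applied after pairing with a test function, \eqref{SZ} is equivalent to
\begin{equation}\label{RZ}
\left\{\begin{aligned}
\imu\partial_tz+\Delta z&=\Re(v)z,\\
\imu\partial_tv+|\na|v&=-h|\na||z|^2,
\end{aligned}\right.
\qquad h(t):=|\cE(t)|^2=e^{-2\gamma\beta(t)-2\gamma^2t},
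\end{equation}
with the same data. The right-hand sides are continuous in $H^{-1}$, so we may use Duhamel's formula.

The decay of $h$ will yield Theorem \ref{Thm-Noise}(i). However, $h$ has no effect on the free wave $e^{\imu t|\na|}Y_0$, which remains as a large potential in the equation for $z$. Scattering of $z$ therefore requires a global bound on $\iint vu\bar w\dd x\dd t$, where $v$ is close to a free wave and $u,w$ are close to free Schr\"odinger solutions.

\subsection{Key ideas of the proof}\

\smallskip
{\bf (i) Free waves as weights.} For suitably transversal free waves $A,B$ on $\R^{1+3}$ with $L^2$ data, we prove that $\iint|A||B|^2<\infty$. In the $TT^*$ argument we pair the datum of each copy of $A$ with the \emph{opposite} test function. What remains is a Radon transform with nonvanishing rotational curvature, and we interpolate as in the Stein--Tomas theorem. The pairing was suggested by the counting arguments of Wolff \cite{W01} and Tao \cite{T03} in bilinear restriction theory. The transversality condition is of the type used by Lee \cite{L06}.

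\smallskip
{\bf (ii) From polynomial to logarithmic losses.} The constants in (i) grow polynomially in the frequency parameters. For free solutions we also prove a convolution estimate with no loss, related to those of Bejenaru and Herr \cite{BH11}. The Cotlar--Stein lemma extends it to piecewise free solutions at the price of a logarithm. We then combine the two bounds as in the logarithmic interpolation of Hadac, Herr and Koch \cite{HHK09}.

\smallskip
{\bf (iii) Large potentials.} As in \cite{HRSZ25,CHN21}, we separate the free wave from $v$. Its effect is small on short intervals. By (i) and (ii), its effect is also small on $[T,\infty)$ when $T$ is large.

\medskip
\paragraph{\bf Notation}
We write $D=-\imu\na$, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2$. The letter $C$ denotes absolute constants unless stated otherwise. Fix $0\le\vartheta\in C_c^\infty((\frac12,2))$ with $\sum_{j\in\Z}\vartheta(2^{-j}r)=1$ for $r>0$. Then $\dot P_\mu=\vartheta(|D|/\mu)$, $P_1=\sum_{\mu\le1}\dot P_\mu$, and $P_\lambda=\dot P_\lambda$ for $\lambda>1$. We use the Strichartz estimates \cite{KT98}
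\begin{equation}\label{Str}
\|e^{\imu t\Delta}g\|_{L^q_tL^r_x}\lesssim\|g\|\quad\big(\tfrac2q+\tfrac3r=\tfrac32,\ q\ge2\big),\qquad
\|e^{\pm\imu t|\na|}g\|_{L^4_{t,x}}\lesssim\|g\|_{\dot H^{1/2}}.
\end{equation}

\section{Weighted estimates}\label{Sec-Weight}

Throughout this section $L\ge2$, so that $L^C$ absorbs absolute constants. Fix a real even $\theta\in C_c^\infty(\R)$ with $\|\theta\|=1$. For $\nu\in\R$ and integers $n\ge1$ set
\[
M_n(t):=t^{1+\imu\nu}(\theta*\theta)(n^{-1}\log t),\qquad K_n(s):=\int_0^\infty M_n(t)e^{-\imu ts}\dd t .
\]
The first lemma is the classical $L^2$ bound under rotational curvature, see \cite[Chapter XI]{S93}. We prove it by the usual homogenization of the phase, in order to track the dependence on $L$.

\begin{lemma}\label{Lem-Radon}
There is an absolute constant $C_0$ with the following property. Let $\Theta$ be real and smooth on $\{(x,y)\in\R^6:|x|,|y|\le1/L\}$, with derivatives of orders $1$ to $8$ bounded by $L$. Suppose that
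\[
H:=\begin{pmatrix}0&\na_y\Theta^T\\ \na_x\Theta&\na_x\na_y\Theta\end{pmatrix}(0,0)\qquad\text{satisfies}\qquad|\det H|\ge1/L .
\]
Then, for $f,g$ supported in the ball of radius $\rho=L^{-C_0}$ about zero,
\[
\Big|\iint K_n(\Theta(x,y))f(x)g(y)\dd x\dd y\Big|\le L^C(1+|\nu|)^3\|f\|\|g\| .
\]
\end{lemma}

\begin{proof}
Decomposing dyadically in $t$ and integrating by parts three times gives $|K_n(s)|\lesssim(1+|\nu|)^3s^{-2}$. This settles the case $|\Theta(0,0)|\ge\rho^{1/2}$, so assume $|\Theta(0,0)|<\rho^{1/2}$.

Let $\cC_r\subset\R^4$ be the convex cone of points $\bx=x_0(1,x)$ with $x_0>0$ and $|x|\le r$. On $\cC_{2\rho}\times\cC_{2\rho}$ put $\Psi(\bx,\by):=x_0y_0\Theta(x,y)$. Its mixed Hessian is
\[
(1-x\cdot\na_x,\na_x)\otimes(1-y\cdot\na_y,\na_y)\,\Theta=H+O(\rho^{1/2}+L\rho).
\]
Since $|H^{-1}|\lesssim L^4$, for $C_0$ large and $x_0\sim1$ we get
\[
|\na_\bx(\Psi(\bx,\by)-\Psi(\bx,\by'))|\gtrsim L^{-4}|\by-\by'|,\qquad
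|\partial_\bx^\alpha(\Psi(\bx,\by)-\Psi(\bx,\by'))|\lesssim L|\by-\by'|\quad(|\alpha|\le6).
\]
Let $\chi_j(\bx)=\vartheta(2^{-j}x_0)\chi(x/\rho)$, where $0\le\chi\in C_c^\infty(B(0,2))$ equals one on $B(0,1)$. Scaling and five integrations by parts yield
\begin{equation}\label{kernel}
\Big|\int\chi_j(\bx)e^{-\imu(\Psi(\bx,\by)-\Psi(\bx,\by'))}\dd\bx\Big|\le L^C2^{4j}(1+2^j|\by-\by'|)^{-5}.
\end{equation}
Define $SG(\bx)=\int_{\cC_{2\rho}}e^{-\imu\Psi(\bx,\by)}G(\by)\dd\by$. By \eqref{kernel} and Schur's test, $\chi_j^{1/2}S$ has norm at most $L^C$ on $L^2(\cC_{2\rho})$. By symmetry and duality, so does $S\chi_j^{1/2}$.

Let $G$ have compact support in $\cC_\rho$, and let $G_l$ be its restriction to $2^l\le y_0<2^{l+1}$. We claim that
\[
\Big|\int\sum_j\chi_j\,SG_l\,\overline{SG_{l'}}\dd\bx\Big|\le L^C2^{-2|l-l'|}\|G_l\|\|G_{l'}\| .
\]
For $|l-l'|\le1$ this follows from the bound on $S\chi_j^{1/2}$. Otherwise, the sum of \eqref{kernel} over $j$ is at most $L^C|\by-\by'|^{-4}\le L^C2^{-4\max(l,l')}$, and we use $\|G_l\|_{L^1}\lesssim2^{2l}\|G_l\|$. Summing over $l,l'$ shows that $S$ has norm at most $L^C$ on $L^2(\cC_\rho)$.

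Finally, take $F(\bx)=n^{-1/2}x_0^{-2+\imu\nu}\theta(n^{-1}\log x_0)f(x)$, and define $G$ from $g$ in the same way. As $\mathrm d\bx=x_0^3\dd x_0\dd x$, we have $\|F\|=\|f\|$ and $\|G\|=\|g\|$. The substitution $t=x_0y_0$ gives $\int F\,SG\dd\bx=\iint K_n(\Theta)fg\dd x\dd y$.
\end{proof}

Put $\varrho:=L^{-C_1}$, where $C_1$ is a sufficiently large absolute constant. We call $(\psi,\zeta)$ an \emph{$L$-pair} if $\psi$ is real and smooth on $B(\zeta,1/L)\subset\R^3$, with derivatives of orders $1$ to $8$ bounded by $L$ there. A \emph{$(\psi,\zeta)$-wave} is a function $e^{-\imu t\psi(D)}a$ with $\|a\|\le1$ and $\supp\hat a\subset B(\zeta,\varrho)$. Given an $L$-pair $(\psi,\zeta)$ for the propagator and $L$-pairs $(\varphi,\eta)$, $(\varphi',\eta')$ for two weights, set
\begin{equation}\label{det}
\cD:=(\na\psi(\zeta)-\na\varphi'(\eta'))^T\adj(\na^2\psi(\zeta))\,(\na\psi(\zeta)-\na\varphi(\eta)),
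\end{equation}
where $\adj$ is the adjugate matrix.

\begin{proposition}[Free waves as weights]\label{Prop-Weight}
Assume $|\cD|\ge1/L$. Let $A$ be a $(\varphi,\eta)$-wave, $A'$ a $(\varphi',\eta')$-wave, and $U(t)=e^{-\imu t\psi(D)}$. Let $0\le\chi\le1$ be supported in $B(\zeta,2\varrho)$, with $\|\hat\chi\|_{L^1}\lesssim1$.
\begin{enumerate}
\item[(i)] If $I,J$ are bounded intervals at positive distance and $F,F'$ have norm at most one in $L^\infty_tL^2_x$, then
\[
\Big|\Big\langle\chi(D)\int_IU(-s)(AF)(s)\dd s,\int_JU(-t)(A'F')(t)\dd t\Big\rangle\Big|\le L^C\Big(\frac{\min(|I|,|J|)}{\dist(I,J)}\Big)^{\frac12}.
\]
\item[(ii)] If $(\varphi',\eta')=(\varphi,\eta)$, then $\iint_{\R^{1+3}}|A||B|^2\dd x\dd t\le L^C$ for every $(\psi,\zeta)$-wave $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1.} We show that, for $F,F'\in L^2(\R^{1+3})$ with compact support in time,
\begin{equation}\label{key}
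\Big|\iint_{s<t}(t-s)^{1+\imu\nu}\langle\chi(D)U(t-s)(AF)(s),(A'F')(t)\rangle\dd s\dd t\Big|\le L^C(1+|\nu|)^3\|F\|\|F'\| .
\end{equation}
Since $(\theta*\theta)(0)=1$, it suffices to prove this with $M_n(t-s)$ in place of $(t-s)^{1+\imu\nu}$, uniformly in $n$.

Let $a,a'$ be the data of $A,A'$, and write $\Xi=(-\varphi(\xi),\xi)$ and $\Xi'=(-\varphi'(\xi'),\xi')$. Up to a constant, the space-time Fourier transform of $AF$ at $Z\in\R^4$ is $\int\tilde F(Z-\Xi)\hat a(\xi)\dd\xi$. Apply Plancherel's theorem and substitute $Z=P+\Xi+\Xi'$ with $P=(\tau,p)$. The integral becomes a constant multiple of
\begin{equation}\label{cross}
\int_{\R^4}\iint\chi(p+\xi+\xi')K_n(\Theta_P(\xi,\xi'))\,\Big[\hat a(\xi)\overline{\tilde F'(P+\Xi)}\Big]\Big[\overline{\hat a'(\xi')}\tilde F(P+\Xi')\Big]\dd\xi\dd\xi'\dd P,
\end{equation}
which converges absolutely. Here
\[
\Theta_P(\xi,\xi')=\tau-\varphi(\xi)-\varphi'(\xi')+\psi(p+\xi+\xi').
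\]
Only those $P$ with $|p+\eta+\eta'-\zeta|\le4\varrho$ contribute. For them, the matrix $H$ associated with $\Theta_P$ at $(\eta,\eta')$ has determinant $-\cD+O(L^4\varrho)$. Hence Lemma \ref{Lem-Radon} applies around $(\eta,\eta')$, with $4L$ in place of $L$.

By Fourier inversion, $\chi(p+\xi+\xi')$ is an integrable superposition of products of a character in $\xi$ and a character in $\xi'$. The inner integral in \eqref{cross} is therefore at most
\[
L^C(1+|\nu|)^3\,\|\hat a(\xi)\tilde F'(P+\Xi)\|_{L^2_\xi}\,\|\hat a'(\xi')\tilde F(P+\Xi')\|_{L^2_{\xi'}} .
\]
The Cauchy--Schwarz inequality in $P$ gives \eqref{key}.

\smallskip
{\bf Step 2.} For (i), we may assume by symmetry that $I$ lies to the left of $J$. Let $\delta=\dist(I,J)$. For $s\in I$ and $t\in J$,
\[
1=(t-s)\int_0^\infty e^{-y\delta}e^{-y(\sup I-s)}e^{-y(t-\inf J)}\dd y .
\]
Absorb the last two factors into $1_IF$ and $1_JF'$. The function on the shorter interval then has $L^2$-norm at most $\min(|I|,|J|)^{1/2}$, and the other has $L^2$-norm at most $y^{-1/2}$. Apply \eqref{key} with $\nu=0$ and integrate in $y$.

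\smallskip
{\bf Step 3.} For (ii), choose $\chi=1$ on $B(\zeta,\varrho)$. Let $F\in L^2$ have compact support in $\{A\ne0\}$. For $\ve>0$ consider the entire function
\[
f(\alpha)=\big\langle|A|^{\alpha/2}\chi(D)(\ve+\partial_t+\imu\psi(D))^{-\alpha}|A|^{\alpha/2}F,F\big\rangle .
\]
It grows at most exponentially in the strip $0\le\Re\alpha\le2$. By Plancherel's theorem, $|f(\imu\nu)|\le e^{\pi|\nu|/2}\|F\|^2$. For $\Re\alpha>0$ the operator between the weights has the kernel
\[
\Gamma(\alpha)^{-1}1_{s<t}(t-s)^{\alpha-1}e^{-\ve|t-s|}\chi(D)U(t-s).
\]
The factor $e^{-\ve|t-s|}$ is an average of the characters $e^{\imu\tau(t-s)}$, and $|A|^{1\pm\imu\nu/2}/A$ has modulus one. Thus \eqref{key} with $A'=A$ gives $|f(2+\imu\nu)|\le L^Ce^{C|\nu|}\|F\|^2$.

The three lines theorem, applied to $e^{\alpha^2}f(\alpha)$, yields $|f(1)|\le L^C\|F\|^2$. As $\ve\to0$,
\[
2\Re f(1)\longrightarrow\Big\|\chi^{1/2}(D)\int U(-s)(|A|^{1/2}F)(s)\dd s\Big\|^2 .
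\]
Assertion (ii) follows by duality.
\end{proof}

\section{Multilinear estimates}\label{Sec-Multi}

\subsection{Functional setting}
Let $V^2$ be the space of right-continuous functions $f\colon\R\to L^2(\R^3)$ with
\[
\|f\|_{V^2}:=\sup_t\|f(t)\|+\sup_{t_0<\dots<t_n}\Big(\sum_k\|f(t_k)-f(t_{k-1})\|^2\Big)^{\frac12}<\infty .
\]
Such functions have one-sided limits everywhere, including at $\pm\infty$. Multiplication by $1_{[a,b)}$ is bounded on $V^2$, uniformly in $a,b$.

An \emph{$N$-step function} is a sum of at most $N$ terms $1_{I_k}(t)g_k$, with disjoint bounded intervals $I_k=[a_k,b_k)$ and $\|g_k\|\le1$. If $f\in V^2$ vanishes outside a bounded interval $[a,b)$, then
\begin{equation}\label{atoms}
f=C\|f\|_{V^2}\sum_{N=1,2,4,\dots}N^{-\frac12}f^{(N)},
\end{equation}
where $f^{(N)}$ is an $N$-step function that vanishes outside $[a,b)$ and takes values in the span of the values of $f$. This decomposition is due to Koch and Tataru \cite{KT05}, see also \cite{HHK09}. To obtain it, approximate $f$ by a step function that starts a new step whenever $f$ has moved by $N^{-1/2}\|f\|_{V^2}$, and telescope.

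Fix a Schwartz function $k$ on $\R$ with integral one and $\supp\hat k\subset[-\frac13,\frac13]$. Given a \emph{modulation threshold} $\sigma>0$, put
\[
f^<:=\int\sigma k(\sigma s)f(\cdot-s)\dd s,\qquad f^>:=f-f^< .
\]
For $2\le q<\infty$, the $L^q_tL^2_x$-norm of $f-f(\cdot-s)$ is $O(|s|^{1/q}\|f\|_{V^2})$, and it is $O((N|s|)^{1/q})$ for an $N$-step function. Hence, in these two cases,
\begin{equation}\label{mod}
\|f^>\|_{L^q_tL^2_x}\lesssim\sigma^{-\frac1q}\|f\|_{V^2},\qquad\text{respectively}\qquad\|f^>\|_{L^q_tL^2_x}\lesssim(N/\sigma)^{\frac1q}.
\end{equation}
If $g$ in \eqref{Str} is replaced by an $N$-step function, an estimate with time exponent $q$ loses a factor $N^{1/q}$. By \eqref{atoms}, the estimates with $q>2$ extend to $V^2$. The same bounds hold for $f^<$, which is an integrable superposition of translates of $f$.

\subsection{Trilinear estimates}
Let $\psi_0(\xi)=|\xi|$, $\psi_1(\xi)=|\xi|^2$, $\psi_2(\xi)=-|\xi|^2$, and $U_j(t)=e^{-\imu t\psi_j(D)}$. Given profiles $f_j(t)$, write $u_j(t)=U_j(t)f_j(t)$ and define
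\[
\cT(f_0,f_1,f_2):=\iint u_0u_1u_2\dd x\dd t=C\int_\R\int_\Sigma e^{-\imu t\Phi}\prod_{j=0}^2\hat f_j(t,\xi_j)\dd\xi_0\dd\xi_1\dd t .
\]
Here $\Sigma=\{\xi_0+\xi_1+\xi_2=0\}$ and $\Phi=|\xi_0|+|\xi_1|^2-|\xi_2|^2$. Set
\[
m(\mu):=(1+|\log\mu|)^3\quad\text{for }\mu\le1,\qquad m(\mu):=\mu^{-\frac14}\quad\text{for }\mu\ge1 .
\]

\begin{theorem}[Trilinear estimate]\label{Thm-Tri}
Let $\mu\in2^\Z$. Let $f_0,f_1,f_2\in V^2$ have compact support in time, and let $\hat f_0(t)$ be supported in $\{\mu/2\le|\xi|\le2\mu\}$. Then
\begin{equation}\label{tri}
|\cT(f_0,f_1,f_2)|\lesssim m(\mu)\|f_0\|_{V^2}\|f_1\|_{V^2}\|f_2\|_{V^2}.
\end{equation}
Moreover, there is an absolute $\delta>0$ such that, if each $f_j$ is an $N_j$-step function and $N_0=1$, then
\begin{equation}\label{tri-gain}
|\cT(f_0,f_1,f_2)|\le C_\mu(N_1N_2)^{\frac12-\delta}.
\end{equation}
\end{theorem}

The proof occupies the rest of this subsection. We first remove the high modulations.

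\begin{lemma}\label{Lem-High}
For $f_j$ as in Theorem \ref{Thm-Tri} and any threshold $\sigma>0$,
\[
|\cT(f_0,f_1,f_2)-\cT(f_0^<,f_1^<,f_2^<)|\lesssim\mu^{\frac12}(\sigma^{-\frac12}+\sigma^{-\frac38})\prod_j\|f_j\|_{V^2}.
\]
If each $f_j$ is an $N_j$-step function, the left-hand side is also $\lesssim(\sigma^{-1/4}+\mu^{1/2}\sigma^{-3/8})(N_0N_1N_2)^{3/8}$.
\end{lemma}

\begin{proof}
The difference equals $\cT(f_0^>,f_1,f_2)+\cT(f_0^<,f_1^>,f_2)+\cT(f_0^<,f_1^<,f_2^>)$. We use H\"older's inequality, \eqref{Str} and \eqref{mod}. In the second term, place the factors in $L^4_{t,x}$, $L^{8/3}_tL^2_x$ and $L^{8/3}_tL^4_x$. The third term is symmetric. In the first term, use $L^2_tL^3_x$, $L^4_tL^3_x$, $L^4_tL^3_x$ and Bernstein's inequality for the first assertion. Use $L^4_tL^2_x$, $L^{8/3}_tL^4_x$, $L^{8/3}_tL^4_x$ for the second.
\end{proof}

From now on let $\bar\mu=\max(1,\mu)$ and $\sigma=c_0\mu\bar\mu$, where $c_0\le1/24$ is a small absolute constant fixed in the next lemma. For dyadic $\lambda\ge\bar\mu$, define the following subsets of $\Sigma$:
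\begin{align*}
\Sigma_\lambda&:=\{\mu/2\le|\xi_0|\le2\mu,\ \ \lambda\le\bar\mu+|\xi_1|<2\lambda,\ \ |\Phi|\le\sigma\},\\
\Sigma_\lambda^*&:=\{\mu/4\le|\xi_0|\le4\mu,\ \ \lambda/2\le\bar\mu+|\xi_1|\le4\lambda,\ \ |\Phi|\le2\sigma\}.
\end{align*}
Writing $\xi_0=r\omega$ with $r=|\xi_0|$, we have on $\Sigma$
\begin{equation}\label{Phi}
\Phi=r-r^2-2r\omega\cdot\xi_1=r+r^2+2r\omega\cdot\xi_2 .
\end{equation}

\begin{lemma}[Convolution estimate]\label{Lem-Conv}
Let $|s|\le2\sigma$, $0<\ve\le\sigma$, and $E=\Sigma_\lambda^*\cap\{|\Phi-s|\le\ve\}$. For nonnegative $g_j\in L^2(\R^3)$,
\[
\int_Eg_0(\xi_0)g_1(\xi_1)g_2(\xi_2)\dd\xi_0\dd\xi_1\lesssim\ve\lambda^{-\frac12}\|g_0\|\|g_1\|\|g_2\| .
\]
\end{lemma}

\begin{proof}
We use two elementary facts.

(a) \emph{If $F$ is continuous on a closed convex subset of $\R^2$ and $F-\frac14|y|^2$ is convex, then $|\{|F-s|\le\ve\}|\lesssim\ve$ for all $s$ and $\ve$.} Indeed, take polar coordinates with radius $R$ about the minimum point of $F$. Then $F-R^2/4$ is nondecreasing along each ray. On the set in question, $R^2$ therefore ranges over an interval of length at most $8\ve$ on each ray.

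(b) \emph{The same bound holds on $\mathbb S^2$ if $F$ is sufficiently close in $C^2$ to the function $\omega_3$.} Where $|\omega_3|\le\frac12$, the derivative of $F$ along meridians is bounded below. On the two remaining caps, apply (a) to $\mp F$ in the coordinates $(\omega_1,\omega_2)$.

Let $\{i,j,k\}=\{0,1,2\}$. Apply the Cauchy--Schwarz inequality first for fixed $\xi_k$ and then in $\xi_k$. This bounds the integral by
\[
\|g_k\|\Big(\int\Big[\int1_Eg_i^2\dd\xi_i\Big]\Big[\int1_Eg_j^2\dd\xi_j\Big]\dd\xi_k\Big)^{\frac12}\le\|g_0\|\|g_1\|\|g_2\|\sup|G|^{\frac12}.
\]
The supremum is over $\xi_i\in\supp g_i$ and $\xi_j'\in\supp g_j$. The set $G$ consists of those $\xi_k$ for which both points of $\Sigma$ determined by $(\xi_k,\xi_i)$ and by $(\xi_k,\xi_j')$ lie in $E$. It suffices to arrange $|G|\lesssim\ve^2/\lambda$. Let $K\ge8$ be a large absolute constant.

\emph{Case $\lambda\le K\mu$.} Take $k=1$. By \eqref{Phi}, the condition involving $\xi_0$ confines $\xi_1$ to a slab of width $O(\ve/\mu)$. The other condition confines $|\xi_1|^2+|\xi_1+\xi_2'|$ to an interval of length $2\ve$. Applying (a) on each plane of the slab gives $|G|\lesssim\ve^2/\mu$.

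\emph{Case $\lambda>K\mu$.} Take $k=0$. Decompose $g_1$ along a grid of cubes $Q$ of side $\mu$. The piece on $Q$ interacts only with $g_2$ on $-Q+\overline B(0,4\mu)$, and these sets have bounded overlap. So we may assume that $q:=-\xi_1-\xi_2'$ satisfies $|q|\lesssim\mu$. Put $p:=\xi_1-\xi_2'$. Adding and subtracting the two expressions in \eqref{Phi}, we find for $r\omega\in G$
\begin{equation}\label{G}
|1-p\cdot\omega-s/r|\le4\ve/\mu,\qquad|r-q\cdot\omega|\le4\ve/\mu .
\end{equation}
If $G\neq\emptyset$, then $|p|\gtrsim\lambda$. Indeed, $|p|\ge2|\xi_1|-|q|\ge\lambda/2-2$ for $K$ large, which suffices when $\lambda>8$. When $\lambda\le8$ we have $\mu<1$, and \eqref{G} gives $|p|\ge1-12c_0\ge\frac12$.

Use $\omega$ and $e=r-q\cdot\omega$ as coordinates. Fix $\Upsilon\in C_c^\infty(\R)$ with $\Upsilon(x)=1/x$ on $[\frac14,4]$. For fixed $e$, the first condition in \eqref{G} confines
\[
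p\cdot\omega+\frac s\mu\Upsilon\Big(\frac{q\cdot\omega+e}\mu\Big)
\]
to an interval of length $8\ve/\mu$. The second summand has $C^2(\mathbb S^2)$-norm $O(c_0\bar\mu)=O(c_0|p|)$. For $c_0$ small, (b) shows that the admissible $\omega$ have measure $O(\ve/(\mu\lambda))$. Therefore $|G|\lesssim\mu^2\cdot\frac\ve\mu\cdot\frac\ve{\mu\lambda}=\ve^2/\lambda$.
\end{proof}

We now localize in frequency so that Section \ref{Sec-Weight} applies. Put
\[
\Lambda:=1+\lambda+\mu^{-1},\qquad L:=\Lambda^{C_2},\qquad\varrho=L^{-C_1},
\]
with $C_2$ a large absolute constant. Then $(\psi_j,\xi_j)$ is an $L$-pair for each $\xi\in\Sigma_\lambda$ and each $j$. Take a smooth nonnegative partition of unity $\chi_a=\chi_*(4(\cdot-a)/\varrho)$, $a\in\frac\varrho4\Z^3$, with $\chi_*$ fixed and supported in $B(0,1)$.

Consider the triples $\mathbf a=(a_0,a_1,a_2)$ for which $\prod_j\supp\chi_{a_j}$ meets $\Sigma_\lambda$. There are at most $\Lambda^C$ of them. Call $\mathbf a$ \emph{resonant} if this product contains a point of $\Sigma_\lambda$ with $|\Phi|\le c_0\mu^2$, and fix such a point $\xi^{\mathbf a}$. Call the remaining triples \emph{intermediate}. Let $\cT^{\rm r}_\lambda$ and $\cT^{\rm i}_\lambda$ be the sums of
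\[
\cT(\chi_{a_0}(D)f_0,\chi_{a_1}(D)f_1,\chi_{a_2}(D)f_2)
\]
over the resonant and the intermediate triples, respectively, and let $\cT_\lambda=\cT^{\rm r}_\lambda+\cT^{\rm i}_\lambda$. The symbols of these forms on $\Sigma$ take values in $[0,1]$ and are supported in $\Sigma^*_\lambda$. The symbol of $\cT_\lambda$ equals one on $\Sigma_\lambda$. On the support of the symbol of $\cT^{\rm i}_\lambda$ we have $|\Phi|\ge c_0\mu^2/2$.

\begin{lemma}[Transversality]\label{Lem-Geo}
Let $\xi=\xi^{\mathbf a}$ and $\xi'=\xi^{\mathbf a'}$ belong to resonant triples, and suppose that $|\xi_k-\xi_k'|\le\varrho$. For $i,i'\ne k$, let $\cD(i,i')$ be the quantity \eqref{det} for the propagator $(\psi_k,\xi_k)$ and the weights $(\psi_i,\xi_i)$, $(\psi_{i'},\xi'_{i'})$.
\begin{enumerate}
\item[(i)] If $\mathbf a=\mathbf a'$, then $|\cD(i,i)|\ge1/L$ for each $i\ne k$.
\item[(ii)] If $\Lambda\ge100$, then $|\cD(i,i')|\ge1/L$ for some $i,i'\ne k$.
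\end{enumerate}
\end{lemma}

\begin{proof}
The group velocities $b_j=\na\psi_j(\xi_j)$ are $b_0=\omega$, $b_1=2\xi_1$ and $b_2=b_1+2r\omega$. By \eqref{Phi},
\begin{equation}\label{vel}
b_0\cdot\omega=1,\qquad b_1\cdot\omega=1-r-\Phi/r,\qquad b_2\cdot\omega=1+r-\Phi/r,\qquad|\Phi/r|\le r/2 .
\end{equation}
Thus $|(b_k-b_i)\cdot\omega|\ge r/2$ for $i\ne k$. The same holds for the primed quantities. We have $\adj\na^2\psi_0=r^{-2}\omega\omega^T$, and $\adj\na^2\psi_k=4\,\mathrm{Id}$ for $k=1,2$. Up to errors smaller than $1/L$, it follows that
\[
\cD(i,i')=\begin{cases}r^{-2}\,[(b_0-b_i)\cdot\omega]\,[(b_0'-b'_{i'})\cdot\omega'],&k=0,\\ 4\,(b_k-b_i)\cdot(b_k'-b'_{i'}),&k=1,2.\end{cases}
\]
This proves (i), and also (ii) for $k=0$.

Let $k\in\{1,2\}$ and $\Lambda\ge100$. Then $|b_k|\ge\frac12$. For $\mu\le\frac18$ or $\mu\ge8$ this follows from \eqref{vel}, and otherwise it follows from $\lambda\ge91$. Hence $b_k\cdot b_k'\ge\frac18$. On the other hand,
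\[
b_k=(b_k-b_0)+\frac{(-1)^k}{2r}(b_k-b_{3-k}),
\]
and likewise for $b_k'$. Expanding $b_k\cdot b_k'$, we see that one of the four products $(b_k-b_i)\cdot(b_k'-b'_{i'})$ has modulus at least $\frac18\Lambda^{-2}$.
\end{proof}

The next two lemmas give complementary bounds for $\cT_\lambda$. The first has good exponents in the numbers of steps, and the second has a good constant.

\begin{lemma}\label{Lem-Poly}
If each $f_j$ is an $N_j$-step function, then $|\cT_\lambda^{\rm r}(f_0,f_1,f_2)|+|\cT_\lambda^{\rm i}(f_0,f_1,f_2)|\le\Lambda^C(N_0N_1N_2)^{3/8}$.
\end{lemma}

\begin{proof}
It suffices to treat one triple $\mathbf a$, and we replace $f_j$ by $\chi_{a_j}(D)f_j$. If $\mathbf a$ is intermediate, use the modulation threshold $c_0\mu^2/4$. Then $\cT(f_0^<,f_1^<,f_2^<)=0$. The claim follows from Lemma \ref{Lem-High}, whose proof only uses $|\xi_0|\lesssim\mu$.

Let $\mathbf a$ be resonant. By a $j$-wave we mean a $(\psi_j,\xi^{\mathbf a}_j)$-wave. Let $i\ne k$, and let $A=U_k(t)g$ be a $k$-wave with $\supp\hat g\subset\supp\chi_{a_k}$. We claim that, for $i$-waves $B_n$ and disjoint bounded intervals $I_n$,
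\begin{equation}\label{div}
\sum_{n=1}^N\int_{I_n}\int|A||B_n|^2\dd x\dd t\le\Lambda^CN^{\frac34}.
\end{equation}
Choose a bump function $\chi$ supported in $B(\xi_k^{\mathbf a},\varrho)$ and equal to one on $B(\xi_k^{\mathbf a},\varrho/2)$. Set
\[
x_n:=\chi(D)\int_{I_n}U_k(-t)\big(\operatorname{sgn}(A)|B_n|^2\big)\dd t .
\]
The left-hand side of \eqref{div} equals $\langle g,\sum_nx_n\rangle$. By Lemma \ref{Lem-Geo}(i), we may use Proposition \ref{Prop-Weight} with either index as the propagator. Part (ii), with propagator $U_i$ and a $k$-wave as weight, gives $\|x_n\|\le\Lambda^C$ by duality. Part (i), with propagator $U_k$ and weights $B_n,B_{n'}$, gives
\[
|\langle x_n,x_{n'}\rangle|\le\Lambda^C\big(|I_n|/\dist(I_n,I_{n'})\big)^{\frac12}.
\]
Fix $n$, and consider only the intervals that are at least as long as $I_n$. The $l$-th of them on either side of $I_n$ is at distance at least $(l-1)|I_n|$. Hence $\|\sum_nx_n\|^2\le\Lambda^CN\sum_{l\le N}l^{-1/2}$, which proves \eqref{div}.

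Now choose the indices so that $N_k\le N_i,N_j$. The steps of $f_k$ and $f_i$ have at most $2N_i$ nonempty intersections. Applying \eqref{div} on each step of $f_k$ and summing with H\"older's inequality, we get $\iint|u_k||u_i|^2\le\Lambda^CN_k^{1/4}N_i^{3/4}$. The same holds with $j$ in place of $i$. By the Cauchy--Schwarz inequality, $\iint|u_0u_1u_2|\le\Lambda^CN_k^{1/4}(N_iN_j)^{3/8}$.
\end{proof}

\begin{lemma}\label{Lem-Log}
Let $f_0,f_1,f_2$ be as in Lemma \ref{Lem-Poly}, and order the indices so that $N_i\le N_j\le N_k$. Then
\[
|\cT_\lambda(f_0,f_1,f_2)|\lesssim\lambda^{-\frac12}(N_jN_k)^{\frac12}\log(\Lambda N_k).
\]
\end{lemma}

\begin{proof}
{\bf Step 1.} The steps of $f_i$ and $f_j$ intersect in at most $2N_j$ intervals. The restrictions of $f_k$ to these intervals have at most $3N_k$ steps in total. By the Cauchy--Schwarz inequality, it suffices to prove
\begin{equation}\label{one}
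|\cT_\lambda(f_0,f_1,f_2)|\lesssim\lambda^{-\frac12}N^{\frac12}\log(\Lambda N)
\end{equation}
when $f_i,f_j$ are unit vectors independent of $t$ and $f_k$ is an $N$-step function.

With such $f_i,f_j$, let the $k$-th argument be any finite sum $f=\sum_n\alpha_n(t)g_n$ with $\alpha_n\in L^1(\R)$ and $g_n\in L^2$. Integration in $t$ evaluates the temporal Fourier transform $\cF_tf$ at $\Phi$. Divide the range of $\Phi$ into intervals of length $\ve$, freeze the continuous functions $\hat\alpha_n$ on each of them, and apply Lemma \ref{Lem-Conv}. Letting $\ve\to0$, we obtain
\begin{equation}\label{FT}
|\cT^{\rm r}_\lambda|\lesssim\lambda^{-\frac12}\int_\R\|\cF_tf(s)\|\dd s,\qquad
|\cT^{\rm i}_\lambda|\lesssim\lambda^{-\frac12}\int_{c_0\mu^2/2\le|s|\le2\sigma}\|\cF_tf(s)\|\dd s .
\end{equation}
For $f=f_k$, each dyadic block of the last integral is $O(N^{1/2})$, by \eqref{mod} with $q=2$ and Plancherel's theorem. There are $O(\log\Lambda)$ blocks, so $\cT^{\rm i}_\lambda$ satisfies \eqref{one}. If $\Lambda<100$, so does $\cT^{\rm r}_\lambda$, by Lemma \ref{Lem-Poly}.

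\smallskip
{\bf Step 2.} It remains to bound $\cT^{\rm r}_\lambda$ for $\Lambda\ge100$. Let $d(t)$ be the distance from $t$ to the endpoints of the steps of $f_k$. Then $f_k=\sum_{l\in\Z}f^l$ in $L^1_tL^2_x$, where $f^l:=\vartheta(2^{-l}d)f_k$. The function $f^l$ is Lipschitz and supported in
\[
E_l:=\{t:2^{l-1}\le d(t)\le2^{l+1}\},
\]
which consists of $O(N)$ intervals of length $O(2^l)$. Thus
\[
\int\|\cF_tf^l(s)\|\dd s\lesssim\|f^l\|_{L^2_{t,x}}^{1/2}\|\partial_tf^l\|_{L^2_{t,x}}^{1/2}\lesssim N^{\frac12}.
\]
Let $S_l$ be the operator on $L^2$ such that $\int(S_lf_i)f_j\dd x$ equals $\cT^{\rm r}_\lambda$ with $f^l$ as its $k$-th argument. By \eqref{FT}, $\|S_l\|\lesssim\lambda^{-1/2}N^{1/2}$. We claim that
\begin{equation}\label{Cot}
\|S_l^*S_{l'}\|+\|S_lS_{l'}^*\|\le\Lambda^CN^22^{-|l-l'|/2}\qquad\text{for }|l-l'|\ge3 .
\end{equation}
Indeed, $\overline{S_lf_i}$ is the sum, over the resonant triples $\mathbf a$ and the components $I$ of $E_l$, of
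\[
\chi_{a_j}(D)\int_IU_j(-t)\overline{\big(U_i(t)\chi_{a_i}(D)f_i\big)\big(U_k(t)\chi_{a_k}(D)f^l(t)\big)}\dd t .
\]
Since $f_k$ is constant on $I$, the product under the bar is dominated by the modulus of the product of an $i$-wave and a $k$-wave. Its conjugate can therefore be written as $AF$ with $\|F\|_{L^\infty_tL^2_x}\le1$, where $A$ is \emph{either} of these two waves.

Pair this term with a term of $\overline{S_{l'}f_i'}$, where $\|f_i'\|=1$, belonging to $\mathbf a'$ and $I'$. The inner product vanishes unless $\chi_{a_j}\chi_{a_j'}\ne0$. In that case Lemma \ref{Lem-Geo}(ii), with propagator $U_j$, provides a choice of the two weights for which Proposition \ref{Prop-Weight}(i) applies, with $\chi=\chi_{a_j}\chi_{a_j'}$. Since $\dist(E_l,E_{l'})\gtrsim2^{\max(l,l')}$, the inner product is at most $\Lambda^C2^{-|l-l'|/2}$. Summation gives the bound for $S_l^*S_{l'}$. Exchanging $i$ and $j$ gives the bound for $S_lS_{l'}^*$.

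The Cotlar--Stein lemma \cite[Chapter VII]{S93} states that finite sums of the $S_l$ have norm at most $\sum_nc_n$ whenever $\|S_l^*S_{l'}\|,\|S_lS_{l'}^*\|\le c_{l-l'}^2$. Consequently,
\[
|\cT^{\rm r}_\lambda(f_0,f_1,f_2)|\lesssim\sum_{n\in\Z}\min\big(\lambda^{-\frac12}N^{\frac12},\Lambda^CN2^{-|n|/4}\big)\lesssim\lambda^{-\frac12}N^{\frac12}\log(\Lambda N).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-Tri}]
For $\sigma=c_0\mu\bar\mu$, the first constant in Lemma \ref{Lem-High} is $O(\bar\mu^{-1/4})$. For both assertions it therefore remains to estimate $\cT(f_0^<,f_1^<,f_2^<)$. In this term the time integral vanishes unless $|\Phi|\le\sigma$. Let $f_{1,\lambda}$ be the restriction of $f_1$ to the frequencies $\lambda\le\bar\mu+|\xi|<2\lambda$. Then
\[
\cT(f_0^<,f_1^<,f_2^<)=\sum_{\lambda\ge\bar\mu}\cT_\lambda(f_0^<,f_{1,\lambda}^<,f_2^<).
\]
Since $f^<$ is an integrable superposition of translates of $f$, it is enough to bound each $\cT_\lambda$ on the original classes of functions.

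By \eqref{atoms} and Lemmas \ref{Lem-Poly} and \ref{Lem-Log}, the norm of $\cT_\lambda$ on compactly supported functions in $V^2$ is at most a constant times
\[
\sum_{N\le N'\le N''}\min\Big(\lambda^{-\frac12}N^{-\frac12}\log(\Lambda N''),\ \Lambda^C(NN'N'')^{-\frac18}\Big)\lesssim\lambda^{-\frac12}(\log\Lambda)^3 .
\]
Here the sum is dyadic. We used the first entry for $N''\le\Lambda^{8C+8}$ and the second otherwise. Summing over $\lambda\ge\bar\mu$ proves \eqref{tri}.

For \eqref{tri-gain}, put $N=N_1N_2$. The same two lemmas give the bound
\[
\sum_{\lambda\ge\bar\mu}\min\big(\lambda^{-\frac12}N^{\frac12}\log(\Lambda N),\ \Lambda^CN^{\frac38}\big).
\]
Splitting the sum at $\lambda=N^{1/(16C)}$ shows that it is at most $C_\mu N^{1/2-\delta}$.
\end{proof}

\subsection{Bilinear estimates}
As in Kato and Tsugawa \cite{KT17}, we combine $V^2$ with the endpoint Strichartz norm. Set
\begin{gather*}
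\|u\|_S:=\|e^{-\imu t\Delta}u\|_{V^2}+\|u\|_{L^2_tL^6_x},\qquad\|v\|_{V^2_{\rm w}}:=\|e^{-\imu t|\na|}v\|_{V^2},\\
\|u\|_\X:=\Big(\sum_{\lambda\ge1}\lambda^2\|P_\lambda u\|_S^2\Big)^{\frac12},\qquad
\|v\|_\Y:=\sum_{\mu<1}m(\mu)\|\dot P_\mu v\|_{V^2_{\rm w}}+\Big(\sum_{\mu\ge1}\|\dot P_\mu v\|^2_{V^2_{\rm w}}\Big)^{\frac12}.
\end{gather*}
Let $I=[a,b)$ with $b\le\infty$. We denote by $\X(I)\subset C(I;H^1)$ and $\Y(I)\subset C(I;\Ll)$ the Banach spaces with norms $\|1_Iu\|_\X$ and $\|1_Iv\|_\Y$. Then
\[
\X(I)\hookrightarrow L^\infty(I;H^1)\cap L^2(I;W^{1,6})\hookrightarrow L^{8/3}(I;W^{1,4}).
\]
For $u\in\X(I)$ and $v\in\Y(I)$, the profiles $e^{-\imu t\Delta}u$ and $e^{-\imu t|\na|}v$ converge in $H^1$ and $\Ll$ as $t\to b$. This holds for each dyadic piece, and hence for the sum by dominated convergence.

Write $\cI F=\int_a^te^{\imu(t-s)\Delta}F(s)\dd s$ and $\cJ F=\int_a^te^{\imu(t-s)|\na|}F(s)\dd s$. By \eqref{Str} and Minkowski's inequality,
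\begin{equation}\label{lin}
\begin{aligned}
\|e^{\imu(t-a)\Delta}g+\cI F\|_{\X(I)}&\lesssim\|g\|_{H^1}+\|F\|_{L^1(I;H^1)},\\
\|e^{\imu(t-a)|\na|}g+\cJ F\|_{\Y(I)}&\lesssim\|g\|_{\Ll}+\|F\|_{L^1(I;\Ll)}.
\end{aligned}
\end{equation}
For bounded $I$ and $F\in L^1(I;L^2)$ we also have
\begin{equation}\label{dual}
\|1_I\cI F\|_S\lesssim\sup_{\|e^{-\imu t\Delta}w\|_{V^2}\le1}\Big|\int_I\int F\bar w\dd x\dd t\Big|,\qquad\|1_I\cI F\|_S\lesssim\|F\|_{L^2(I;L^{6/5})}.
\end{equation}
For the $V^2$ part of the first bound, test with profiles $\sum_k1_{I_k}g_k$ such that $\sum_k\|g_k\|^2\le1$. The same argument applies to $\cJ$ in $V^2_{\rm w}$. For the $L^2_tL^6_x$ part, test with $w=1_I\int_t^be^{\imu(t-s)\Delta}G(s)\dd s$. Its profile has $V^2$-norm $O(\|G\|_{L^2_tL^{6/5}_x})$, by the dual of \eqref{Str} on each interval of a partition. This last observation and the inhomogeneous endpoint estimate $\|\cI F\|_{L^2_tL^6_x}\lesssim\|F\|_{L^2_tL^{6/5}_x}$ of \cite{KT98} give the second bound.

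\begin{proposition}[Bilinear estimates]\label{Prop-Bil}
Uniformly in $I$, we have
\begin{align}
\|\cI(\Re(v)u)\|_{\X(I)}&\lesssim\|v\|_{\Y(I)}\|u\|_{\X(I)},\label{B1}\\
\|\cJ(|\na|(u\bar w))\|_{\Y(I)}&\lesssim\|u\|_{\X(I)}\|w\|_{\X(I)},\label{B2}\\
\|\cJ(h|\na|(u\bar w))\|_{\Y(I)}&\lesssim\|h\|_{L^4(I)}\|u\|_{L^{8/3}(I;W^{1,4})}\|w\|_{L^{8/3}(I;W^{1,4})}.\label{B3}
\end{align}
\end{proposition}

\begin{proof}
By exhaustion we may assume that $I$ is bounded, and we extend all functions by zero. Write $u_\lambda=P_\lambda u$ and $v_\mu=\dot P_\mu v$. Both $\iint\bar vu\bar w$ and the complex conjugate of $\iint vu\bar w$ are of the form $\cT$. Hence \eqref{tri} and \eqref{dual} give
\begin{equation}\label{B1a}
\|1_IP_\lambda\cI(\Re(v_\mu)u_{\lambda'})\|_S\lesssim m(\mu)\|v_\mu\|_{V^2_{\rm w}}\|u_{\lambda'}\|_S .
\end{equation}
Since $\sum_\mu m(\mu)\|v_\mu\|_{V^2_{\rm w}}\lesssim\|v\|_\Y$, Young's inequality for sequences handles all terms in \eqref{B1} with $\lambda'>\lambda/64$.

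Let $\lambda'\le\lambda/64$. Then $\lambda\ge64$, only $\mu\sim\lambda$ contributes, and $|\Phi|\ge\lambda^2/8$. Decompose the profiles at the modulation threshold $\lambda^2/16$, and use the superscripts $<$ and $>$ also for the corresponding functions. By Bernstein's inequality and \eqref{mod},
\[
\|u_{\lambda'}^>\|_{L^2_tL^3_x}\lesssim\lambda^{-1}\lambda'^{\frac12}\|u_{\lambda'}\|_S,\qquad
\|u_{\lambda'}^<\|_{L^2_tL^\infty_x}\le\|u_{\lambda'}\|_{L^2_tL^\infty_x}+\|u_{\lambda'}^>\|_{L^2_tL^\infty_x}\lesssim\lambda'^{\frac12}\|u_{\lambda'}\|_S .
\]
We estimate $\Re(v_\mu)u^>_{\lambda'}$ in $L^2_tL^{6/5}_x$, placing $v_\mu$ in $L^\infty_tL^2_x$. For $\Re(v_\mu)u^<_{\lambda'}$ we use the first bound in \eqref{dual}. The term with three low modulations vanishes, so either $v_\mu$ or the test function has high modulation. That factor is placed in $L^2_{t,x}$, where it gains $\lambda^{-1}$, and the other in $L^\infty_tL^2_x$. Altogether, \eqref{B1a} holds with $\lambda^{-1}\lambda'^{1/2}$ in place of $m(\mu)$. Since $\sum_{\lambda'}\lambda'^{1/2}\|u_{\lambda'}\|_S\lesssim\|u\|_\X$, multiplying by $\lambda$ and taking the $\ell^2$-norm completes the proof of \eqref{B1}.

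For \eqref{B2}, note that one of $u,w$ has frequency $\gtrsim\mu$ in $\dot P_\mu(u\bar w)$. Duality and \eqref{tri} give
\[
\|1_I\dot P_\mu\cJ(|\na|(u\bar w))\|_{V^2_{\rm w}}\lesssim\min(\mu,1)\,m(\mu)\|u\|_\X\|w\|_\X,
\]
which is summable with the weights in the $\Y$-norm. Finally, \eqref{B3} follows from \eqref{lin}, the bound $\||\na|g\|_{\Ll}\lesssim\|g\|_{H^1}$, and H\"older's inequality.
\end{proof}

\section{Well-posedness up to the maximal existence time}\label{Sec-WP}

Let $v_L=e^{\imu t|\na|}g$ be a free wave with $g\in L^2$. We call $I=[a,b)$ \emph{good} for $v_L$ if the operator $u\mapsto\cI(\Re(v_L)u)$ has norm at most $\frac14$ on $\X(I)$.

\begin{lemma}[Large free wave potentials]\label{Lem-Good}
\
\begin{enumerate}
\item[(i)] There is $\ell>0$ such that every interval of length at most $\ell$ is good. It can be chosen uniformly for $g$ in compact subsets of $L^2$.
\item[(ii)] If $g\in\Ll$, then $[T,\infty)$ is good for all sufficiently large $T$.
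\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $M$ is large, the part of $g$ with frequencies above $M$ is small in $\Ll$, and \eqref{B1} applies. The remaining part of $v_L$ is bounded in $W^{1,\infty}$ by $CM^{5/2}\|g\|$. By \eqref{lin}, it contributes at most $C|I|M^{5/2}\|g\|$ to the operator norm.

(ii) We show that the norm on $\X([T,\infty))$ tends to zero as $T\to\infty$. By \eqref{B1} and density, we may assume that $\|g\|=1$ and $\supp\hat g\subset\{\mu/2\le|\xi|\le2\mu\}$ for some $\mu$. Let $\eta(T)$ be the supremum of $|\cT(\bar g,1_Jg_1,1_Jg_2)|$ over bounded intervals $J\subset[T,\infty)$ and unit vectors $g_1,g_2$.

Suppose that $\eta(T)>\eta_0>0$ for all $T$. For any $N$ we can then choose $N$ disjoint intervals on which the value exceeds $\eta_0$. Adjusting phases, we obtain $N$-step functions $f_1,f_2$ with $\cT(\bar g,f_1,f_2)\ge N\eta_0$. The constant profile $\bar g$ agrees with a $1$-step function on their supports, so this contradicts \eqref{tri-gain} for large $N$. Hence $\eta(T)\to0$.

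For $N_1$- and $N_2$-step functions $f_1,f_2$ supported in $[T,\infty)$, we now have
\[
|\cT(\bar g,f_1,f_2)|\le\min\big((N_1+N_2)\eta(T),\ C_\mu(N_1N_2)^{\frac12-\delta}\big).
\]
By \eqref{atoms} and dominated convergence, the norm of $\cT(\bar g,\cdot,\cdot)$ on $V^2$-functions compactly supported in $[T,\infty)$ tends to zero. So \eqref{B1a} holds for $v_L$ on $[T,\infty)$ with a constant that tends to zero, uniformly in $\lambda,\lambda'$. As $\mu$ is fixed, only $\lambda'\gtrsim_\mu\lambda$ contributes, and summation proves the claim.
\end{proof}

Let $c_h(I)$ be the norm of the map $(u,w)\mapsto\cJ(h|\na|(u\bar w))$ from $\X(I)\times\X(I)$ to $\Y(I)$. By \eqref{B3} and \eqref{B2},
\begin{equation}\label{ch}
c_h(I)\lesssim\|h\|_{L^4(I)},\qquad\text{and}\qquad c_h(I)\lesssim1\quad\text{if }h\equiv1 .
\end{equation}

\begin{lemma}\label{Lem-Step}
There are absolute constants $\ve_*>0$ and $C_*\ge2$ with the following property. Let $I=[a,b)$ be good for $v_L$, and assume that
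\[
\|w_a\|_{\Ll}\le\ve_*,\qquad c_h(I)\|z_a\|_{H^1}^2\le\ve_* .
\]
Then \eqref{RZ} has a solution $(z,v_L+w)$ on $I$ with $z(a)=z_a$, $w(a)=w_a$, and
\[
\sup_{t\in I}\|z(t)\|_{H^1}+\|z\|_{\X(I)}\le C_*\|z_a\|_{H^1},\qquad\|w-e^{\imu(t-a)|\na|}w_a\|_{\Y(I)}\le C_*c_h(I)\|z_a\|_{H^1}^2 .
\]
\end{lemma}

\begin{proof}
Set $w[z]:=e^{\imu(t-a)|\na|}w_a+\imu\cJ(h|\na||z|^2)$, and consider the map
\[
z\mapsto e^{\imu(t-a)\Delta}z_a-\imu\cI(\Re(v_L+w[z])z)
\]
on the ball of radius $R=2C\|z_a\|_{H^1}$ in $\X(I)$, with $C$ from \eqref{lin}. On this ball,
\[
\|w[z]\|_{\Y(I)}\lesssim\ve_*,\qquad\|w[z]-w[z']\|_{\Y(I)}\le2Rc_h(I)\|z-z'\|_{\X(I)} .
\]
By \eqref{B1}, the image has norm at most $R/2+(\frac14+C\ve_*)R$, and the Lipschitz constant is at most $\frac14+C\ve_*$. For $\ve_*$ small the map is a contraction of the ball, and its fixed point satisfies the stated bounds.
\end{proof}

We will use the following observation twice.

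\begin{lemma}\label{Lem-Reg}
Let $I=[a,b)$ be good for $v_L$, and let $\|w\|_{\Y(I)}$ be smaller than a suitable absolute constant. If $z\in C(I;H^1)$ solves $\imu\partial_tz+\Delta z=\Re(v_L+w)z$, then $z\in\X(I)$, with $\|z\|_{\X(I)}\le2C\|z(a)\|_{H^1}$ and $C$ from \eqref{lin}.
\end{lemma}

\begin{proof}
By \eqref{B1} and a Neumann series, this linear equation has a solution $\tilde z\in\X(I)$ with $\tilde z(a)=z(a)$ and the stated bound. The difference $z-\tilde z$ lies in $C(I;H^1)\cap C^1(I;H^{-1})$. Since the potential is real, $\frac{\mathrm d}{\mathrm dt}\|z-\tilde z\|^2=0$. Thus $z=\tilde z$.
\end{proof}

\begin{proposition}\label{Prop-Max}
System \eqref{SZ} has a unique maximal solution in the sense of Definition \ref{Def}.
\end{proposition}

\begin{proof}
Fix a continuous path $h$. Given data in $H^1\times L^2$ at time $a$, let $v_L$ be the free wave with the given wave datum, and let $w_a=0$. By Lemma \ref{Lem-Good}(i) and \eqref{ch}, Lemma \ref{Lem-Step} yields a solution of \eqref{RZ} on a short interval $I$.

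Let $(z,v)$ be any solution with these data and the regularity in Definition \ref{Def}. By \eqref{B3}, $\|v-v_L\|_{\Y(I)}$ is small after shrinking $I$. Lemma \ref{Lem-Reg} places $z$ in the ball used in the proof of Lemma \ref{Lem-Step}, so $z$ is the fixed point. Local existence and uniqueness give a unique maximal solution on an interval $[0,\tau^*)$.

If $\tau^*>t$, the trajectory on $[0,t]$ is compact. Hence finitely many applications of Lemma \ref{Lem-Step} cover $[0,t]$. Each fixed point depends continuously on $(z_a,w_a,h)$. It follows that the paths $h|_{[0,t]}$ with $\tau^*>t$ form an open subset of $C([0,t])$, on which $(z(t),v(t))$ is a continuous function of the path. So $\tau^*$ is a stopping time and $(X,Y)=(\cE z,v)$ is adapted.
\end{proof}

\section{Regularization by noise}\label{Sec-Noise}

\begin{proof}[Proof of Theorem \ref{Thm-Noise}]
The maximal solution is given by Proposition \ref{Prop-Max}. Let $v_L=e^{\imu t|\na|}Y_0$ and $w=v-v_L$. Take $\ell$ from Lemma \ref{Lem-Good}(i), and put
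\[
I_n:=[n\ell,(n+1)\ell),\qquad\kappa:=\ell^{-1}\log(2C_*^2).
\]
These depend only on $Y_0$. We may assume $\gamma^2\ge\max(2\kappa,1)$, since for smaller $|\gamma|$ the assertion is empty once the constant in the theorem is large.

\smallskip
{\bf Step 1: Global existence.} On $I_n$ we have $C_*^{2n}\le2^{-n}e^{\kappa t}$. By \eqref{ch}, there is an absolute $\ve_1>0$ such that on the event
\[
\Omega_\gamma:=\big\{\|X_0\|_{H^1}^2\|e^{\kappa t}h\|_{L^4(0,\infty)}\le\ve_1\big\}
\]
the numbers $\delta_n:=C_*^{2n+1}c_h(I_n)\|X_0\|_{H^1}^2$ satisfy $\sum_{n\ge0}\delta_n\le\ve_*$. On this event, induction with Lemma \ref{Lem-Step} shows that the solution exists on each $I_n$, with
\[
\|z(n\ell)\|_{H^1}\le C_*^n\|X_0\|_{H^1},\qquad\|w(n\ell)\|_{\Ll}\le\sum_{j<n}\delta_j,\qquad\|w-e^{\imu(t-n\ell)|\na|}w(n\ell)\|_{\Y(I_n)}\le\delta_n .
\]
Thus $\tau^*=\infty$. The profile of $w$ is the sum of the profiles of these increments, each extended by zero to the left of $I_n$ and by its limit to the right. Hence
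\begin{equation}\label{wsmall}
\|w\|_{\Y([T,\infty))}\lesssim\ve_*\qquad\text{for all }T\ge0 .
\end{equation}
In particular, $e^{-\imu t|\na|}Y(t)=Y_0+e^{-\imu t|\na|}w(t)$ converges in $L^2$. Moreover,
\[
\|X(t)\|_{H^1}=h(t)^{\frac12}\|z(t)\|_{H^1}\le C_*\|X_0\|_{H^1}e^{-\gamma\beta(t)-\gamma^2t+\kappa t/2}.
\]
Since $\beta(t)/t\to0$ almost surely and $\kappa\le\gamma^2/2$, assertion (i) holds almost surely on $\Omega_\gamma$.

\smallskip
{\bf Step 2: Scattering.} Let $Y_0\in\Ll$. By Lemma \ref{Lem-Good}(ii), some interval $[T,\infty)$ is good. If $\ve_*$ was chosen small enough, \eqref{wsmall} and Lemma \ref{Lem-Reg} give $z\in\X([T,\infty))$ on $\Omega_\gamma$. Therefore $e^{-\imu t\Delta}z(t)$ converges in $H^1$, which is (ii).

\smallskip
{\bf Step 3: The probability of $\Omega_\gamma$.} We use Dufresne's identity \cite{D90}. If $B$ is a standard Brownian motion and $p>0$, then $\int_0^\infty e^{2(B(s)-ps)}\dd s$ has the law of $1/(2G_p)$, where $G_p$ has density $x^{p-1}e^{-x}/\Gamma(p)$ on $(0,\infty)$. With $s=16\gamma^2t$ and $B(s)=-4\gamma\beta(t)$, we obtain
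\[
\|e^{\kappa t}h\|_{L^4(0,\infty)}^4=\int_0^\infty e^{-8\gamma\beta(t)-(8\gamma^2-4\kappa)t}\dd t\overset{\rm law}{=}\frac1{32\gamma^2G_p},\qquad p=\frac14-\frac\kappa{8\gamma^2}\in\Big[\frac3{16},\frac14\Big].
\]
Since $\mathbb P(G_p<x)\le x^p/\Gamma(1+p)$,
\[
\mathbb P(\Omega\setminus\Omega_\gamma)\lesssim\big(\|X_0\|_{H^1}^8\gamma^{-2}\big)^p\le(1+\|X_0\|_{H^1}^2)\,|\gamma|^{-\frac12}\,|\gamma|^{\kappa/(4\gamma^2)}.
\]
The last factor is bounded in terms of $\kappa$ for $|\gamma|\ge1$. This completes the proof.
\end{proof}

\section{Scattering without noise}\label{Sec-Det}

\begin{proof}[Proof of Theorem \ref{Thm-Det}]
Now $h\equiv1$, so $c_h(I)\lesssim1$ on every interval, by \eqref{ch}. By Lemma \ref{Lem-Good}, $[0,\infty)$ can be partitioned into finitely many intervals $I_0,\dots,I_n$ that are good for $v_L=e^{\imu t|\na|}Y_0$. If $C_*^{2n+1}\|X_0\|_{H^1}^2$ is sufficiently small, the induction in Step 1 of the previous proof applies to these intervals. It gives a global solution with $X\in\X(I_n)$ and $Y-v_L\in\Y(I_n)$ on the unbounded interval $I_n$. Both profiles therefore converge.

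If $\|Y_0\|_{\Ll}\le\ve_*$, we apply Lemma \ref{Lem-Step} once, with $v_L=0$, $w_a=Y_0$ and $I=[0,\infty)$. The required smallness of $\|X_0\|_{H^1}$ is then independent of $Y_0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BRZ17} V. Barbu, M. R\"ockner, D. Zhang, \emph{Stochastic nonlinear Schr\"odinger equations: no blow-up in the non-conservative case}, J. Differential Equations 263 (2017).
\bibitem{BH11} I. Bejenaru, S. Herr, \emph{Convolutions of singular measures and applications to the Zakharov system}, J. Funct. Anal. 261 (2011).
\bibitem{BC96} J. Bourgain, J. Colliander, \emph{On wellposedness of the Zakharov system}, Internat. Math. Res. Notices (1996).
\bibitem{CHN21} T. Candy, S. Herr, K. Nakanishi, \emph{Global wellposedness for the energy-critical Zakharov system below the ground state}, Adv. Math. 384 (2021).
\bibitem{CHN23} T. Candy, S. Herr, K. Nakanishi, \emph{The Zakharov system in dimension $d\ge4$}, J. Eur. Math. Soc. 25 (2023).
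\bibitem{D90} D. Dufresne, \emph{The distribution of a perpetuity, with applications to risk theory and pension funding}, Scand. Actuar. J. (1990).
\bibitem{G16} Z. Guo, \emph{Sharp spherically averaged Strichartz estimates for the Schr\"odinger equation}, Nonlinearity 29 (2016).
\bibitem{GLNW14} Z. Guo, S. Lee, K. Nakanishi, C. Wang, \emph{Generalized Strichartz estimates and scattering for 3D Zakharov system}, Comm. Math. Phys. 331 (2014).
\bibitem{GN14} Z. Guo, K. Nakanishi, \emph{Small energy scattering for the Zakharov system with radial symmetry}, Int. Math. Res. Not. (2014).
\bibitem{GN26} Z. Guo, K. Nakanishi, \emph{Global dynamics above the ground state energy for the 3D Zakharov system}, arXiv:2608.14993.
\bibitem{HHK09} M. Hadac, S. Herr, H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).
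\bibitem{HPS13} Z. Hani, F. Pusateri, J. Shatah, \emph{Scattering for the Zakharov system in 3 dimensions}, Comm. Math. Phys. 322 (2013).
\bibitem{HRSZ25} S. Herr, M. R\"ockner, M. Spitz, D. Zhang, \emph{The three dimensional stochastic Zakharov system}, Ann. Probab. 53 (2025); arXiv:2301.02089.
\bibitem{HRSZ24} S. Herr, M. R\"ockner, M. Spitz, D. Zhang, \emph{The energy-critical stochastic Zakharov system}, arXiv:2410.05034.
\bibitem{KT17} I. Kato, K. Tsugawa, \emph{Scattering and well-posedness for the Zakharov system at a critical space in four and more spatial dimensions}, Differential Integral Equations 30 (2017).
\bibitem{KT98} M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).
\bibitem{KT05} H. Koch, D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. 58 (2005).
\bibitem{L06} S. Lee, \emph{Bilinear restriction estimates for surfaces with curvatures of different signs}, Trans. Amer. Math. Soc. 358 (2006).
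\bibitem{L26} J. Liu, \emph{Finite-time blow-up for radial negative-energy solutions of the Zakharov system in two and three dimensions}, arXiv:2611.38976.
\bibitem{SZZ26} M. Spitz, D. Zhang, Z. Zhao, \emph{The stochastic Zakharov system in dimension $d\ge4$: Local well-posedness and regularization by noise for scattering}, arXiv:2604.11787.
\bibitem{S93} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.
\bibitem{T03} T. Tao, \emph{A sharp bilinear restriction estimate for paraboloids}, Geom. Funct. Anal. 13 (2003).
\bibitem{W01} T. Wolff, \emph{A sharp bilinear cone restriction estimate}, Ann. of Math. 153 (2001).
\bibitem{Y26} Y. Yin, \emph{Smooth asymptotically self-similar blow up for the scalar Zakharov system in dimension $3$}, arXiv:2611.12052.
\end{thebibliography}

\end{document}
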